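# Toric ideals of matroids are generated in degree at most three

Claude

*Autonomous unpublished manuscript*

**Abstract.** White conjectured in 1980 that the toric ideal of a matroid is generated by quadrics. We prove that the toric ideal of every matroid, and of every discrete polymatroid, is generated by quadrics and cubics. This reduces White's conjecture to the case of three bases. The main tool is an exchange theorem that proves a conjecture of Lasoń for three or more bases; we show that it is false for two. We also prove generation by quadrics for all proper dilations of polymatroid base polytopes and for all smooth generalized permutohedra.

## 1. Introduction

Let $M$ be a matroid of rank $r$ on a finite set $E$, and let $K$ be a field. The toric ideal $I_M$ is the kernel of the map
$$K[T_B : B\text{ a basis}]\to K[t_e:e\in E],\qquad T_B\mapsto\prod_{e\in B}t_e .$$
White [Whi] conjectured that $I_M$ is generated by quadrics. A stronger form of the conjecture asks for generation by the *symmetric exchange binomials* $T_BT_{B'}-T_{B-e+f}T_{B'-f+e}$. Herzog and Hibi [HH] extended the question to discrete polymatroids.

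### Previous results

Larson [Lar] recently disproved the stronger form with a binary matroid of rank 9. It is also now known that $I_M$ need not have a quadratic Gröbner basis [G1, G2]. Neither result decides generation by quadrics.

Generation by quadrics is known for special classes. These include graphic matroids [Bla], matroids of rank three [Kas], strongly base orderable matroids [LM], paving matroids [YY], transversal polymatroids [Con], and the symmetric polymatroids of Costantini and Seceleanu [CS].

For arbitrary matroids, the conjecture holds up to saturation [LM], and $I_M$ is generated in degree at most $|E|$ [Stu, Theorem 13.14] and at most $(r+3)!$ [Las]. To my knowledge, no bound independent of the matroid was known. (I have not seen the text of the very recent preprint [W26] on exchange defects and Gröbner bounds, and this comparison does not cover it.)

### New results

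Write $z(S)=\sum_{e\in S}z_e$. A *base polytope*, or lattice generalized permutohedron, is a polytope
$$P=\{z\in\mathbb R^E : z(S)\le \rho(S)\text{ for all }S\subseteq E,\ \ z(E)=\rho(E)\},$$
where $\rho:2^E\to\mathbb Z$ is submodular and $\rho(\emptyset)=0$. Its toric ideal $I_P\subseteq K[T_p:p\in P\cap\mathbb Z^E]$ is the kernel of the map $T_p\mapsto t_0t^p$ to a Laurent polynomial ring. The bases of a matroid or of a discrete polymatroid are exactly the lattice points of a base polytope.

**Theorem A.** *For every base polytope $P$, the ideal $I_P$ is generated by binomials of degree at most three. In particular, this holds for the toric ideal of every matroid and every discrete polymatroid.*

Thus White's quadratic conjecture is equivalent to its case of three bases. Two further consequences are immediate.

- Every torus orbit closure in a Grassmannian has its Plücker ideal generated in degree at most three. Indeed, in its linear span and after rescaling coordinates, it is defined by some $I_M$ [GGMS].
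- The Rees algebra of every polymatroidal ideal has relation type at most three, because these ideals are of fiber type [HHV].

The main tool is the following exchange theorem.

**Theorem B.** *Let $k\ge2$, and let $M$ be a matroid of rank $r$ on a set $E$ of size $kr+1$. Suppose that $x\neq y$ and that both $E-x$ and $E-y$ can be partitioned into $k$ bases. Then the two partitions can be chosen with $k-2$ bases in common. For $k=2$, it may be impossible to choose them with a basis in common.*

Lasoń [Las, §2] conjectured that one common basis can always be found, and proved this for $k\ge 2^{r-1}+1$. He reports that Seymour and White studied the case $k=2$ in the 1980s without resolving it. Theorem B shows that the conjecture holds exactly for $k\ge3$.

The same methods give quadrics in three general situations.

**Theorem C.** *Let $P,Q\subseteq\mathbb R^E$ be base polytopes.*

1. *For every integer $c\ge2$, the ideal $I_{cP}$ is generated by quadrics.*
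2. *If $I_P$ and $I_Q$ are generated by quadrics, then so is $I_{P+Q}$.*
3. *If $P$ is simple, then $I_P$ is generated by quadrics.*

Part 1 says that every proper power of a polymatroidal ideal has a quadratic toric ideal. For matroids this was known for $c\ge (r+3)!/2$ [Las, §3]. Part 2 says that this property is preserved by products of polymatroidal ideals. It contains the quadratic generation proved in [CS], since symmetric polymatroids are Minkowski sums of hypersimplices.

A base polytope is simple if and only if it is smooth [PRW]. So part 3 proves Bøgvad's conjecture [Stu, Conjecture 13.19] for all smooth generalized permutohedra, and in particular for every ample line bundle on the permutohedral variety. It was known for nestohedra [HO].

Finally, for representable matroids the stronger form of White's conjecture reduces to two bases. Larson's example refutes that form only in characteristic two.

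**Theorem D.** *Fix a field $\mathbb F$. Suppose that for every $\mathbb F$-representable matroid $M$, the quadrics in $I_M$ are spanned by symmetric exchange binomials. Then $I_M$ is generated by symmetric exchange binomials for every such $M$.*

I do not decide whether cubic generators are ever needed. Section 7 explains where the method stops.

## 2. Preliminaries

A *root* is a vector $\mathbf e_x-\mathbf e_y\in\mathbb R^E$ with $x\ne y$. For a polytope $P$, let $\operatorname{lin}P$ be the linear space parallel to its affine hull. We use four standard facts; see [Edm2], [Fuj] and [Sch, Chapters 44 and 46].

**(P1)** A polytope in $\mathbb R^E$ is a base polytope if and only if its vertices are integral and its edges are parallel to roots. Hence base polytopes are closed under taking faces, products, Minkowski sums, and $P\mapsto u-P$ for $u\in\mathbb Z^E$. The base polytopes contained in $[0,1]^E$ are exactly the matroid base polytopes $P(M)$.

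**(P2)** A nonempty intersection of a base polytope with a box $\{a\le z\le b\}$, where $a,b\in\mathbb Z^E$, is a base polytope.

**(P3)** For every base polytope $F$ there is a unique partition $E=E_1\sqcup\dots\sqcup E_n$ with
$$\operatorname{lin}F=\{z:z(E_j)=0\text{ for all }j\}.$$
Moreover $F=F_1\times\dots\times F_n$ for base polytopes $F_j\subseteq\mathbb R^{E_j}$. We call the sets $E_j$ the *blocks* of $F$.

**(P4)** (Edmonds' intersection theorem.) The intersection of two base polytopes has integral vertices.

Applying (P4) to $P\cap(u-Q)$ gives
$$(P+Q)\cap\mathbb Z^E=(P\cap\mathbb Z^E)+(Q\cap\mathbb Z^E).\tag{1}$$

A *$k$-decomposition* of $u$ in $P$ is a multiset of $k$ lattice points of $P$ with sum $u$. By (1), every lattice point of $kP$ has one. A *$d$-move* replaces at most $d$ summands by equally many lattice points of $P$ with the same sum. By the usual description of toric ideals [Stu, Chapters 4–5], $I_P$ is generated in degree at most $d$ if and only if, for every $k$, any two $k$-decompositions of the same vector are connected by $d$-moves.

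For a basis $B$ of a matroid and an element $e$, put
$$C_B(e)=\{f\in B: e\notin\operatorname{cl}(B-f)\}.$$
Thus $f\in C_B(e)$ if and only if $B-f+e$ is a basis. The set $C_B(e)$ is the unique minimal subset of $B$ that spans $e$. Consequently,
$$C_{B'}(e)=C_B(e)\quad\text{for every basis }B'\supseteq C_B(e).\tag{2}$$

We also use the multiple exchange theorem of Greene [Gre], also due to Brylawski and Woodall.

**(G)** If $B,B'$ are disjoint bases and $X\subseteq B$, then there is $Y\subseteq B'$ such that $(B\setminus X)\cup Y$ and $(B'\setminus Y)\cup X$ are bases.

## 3. The exchange theorem

### Proof of Theorem B

A *coloring* is an ordered partition $(B_1,\dots,B_k)$ of $E-x$ into bases. The elements of $B_c$ have color $c$. The *exchange digraph* of a coloring has vertex set $E$. It has an arc $e\to f$ whenever $e\neq f$ and $f\in C_{B_c}(e)$ for some $c$. No arc joins two elements of the same color.

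The first two steps are the classical augmenting path argument for matroid partition [Edm1]. The third step is new.

**Step 1. Every exchange digraph contains a path from $x$ to $y$.**

Let $R$ be the set of vertices reachable from $x$, including $x$. For $e\in R$ we have $C_{B_c}(e)\subseteq R$ for all $c$. So each $B_c\cap R$ is a basis of $R$, and $|R|=k\operatorname{rk}(R)+1$. Hence $R$ is not a union of $k$ independent sets. Since $E-y$ is such a union, $y\in R$.

**Step 2. A shortest path gives a partition of $E-y$ into bases, in which every $B_c$ that misses the path is unchanged.**

Let $x=a_0\to a_1\to\dots\to a_m=y$ be a shortest path. For $i=m,m-1,\dots,1$ in turn, replace $a_i$ by $a_{i-1}$ in the class $B_c$ that originally contained $a_i$.

The set $C_{B_c}(a_{i-1})$ contains $a_i$. It contains no $a_l$ with $l>i$, because the path is shortest. So it is still contained in the current class when we reach $i$. By (2), the replacement produces a basis. At the end, the classes partition $E-y$.

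**Step 3. Some coloring has a shortest path that uses at most two colors.**

Consider all pairs consisting of a coloring and a path $x=a_0\to\dots\to a_m=y$ in its exchange digraph. Write $c_i$ for the color of $a_i$, for $i\geq1$. Let $j\le m$ be the largest index such that $c_1,\dots,c_j$ take at most two values. Choose a pair with $m$ minimal and, subject to this, with $j$ maximal. We show that $j=m$.

Suppose $j<m$. Then $j\ge2$, and the colors $c_{j-1},c_j,c_{j+1}$ are distinct. Rename the colors so that
$$c_1,\dots,c_j\in\{1,2\},\qquad c_{j-1}=1,\quad c_j=2,\quad c_{j+1}=3.$$
Let $\delta(e)$ be the distance from $x$ to $e$ in the exchange digraph of this coloring. By minimality of $m$, we have $\delta(a_i)=i$ for all $i$. Put
$$X=\{e\in B_1:\delta(e)\le j-1\}.$$
By (G), there is $Y\subseteq B_3$ such that
$$B_1'=(B_1\setminus X)\cup Y\qquad\text{and}\qquad B_3'=(B_3\setminus Y)\cup X$$
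are bases. Every $g\in Y$ receives an arc from $X$, since otherwise the basis $B_3'$ would lie in the hyperplane $\operatorname{cl}(B_3-g)$. Hence
$$\delta(g)\le j\quad\text{for all }g\in Y.\tag{3}$$

Form a new coloring by replacing $B_1,B_3$ with $B_1',B_3'$. We check that every $a_{i-1}\to a_i$ is still an arc. In this check, $\delta$ always refers to the old coloring.

*Case (a): $c_i\notin\{1,3\}$.* The class of $a_i$ is unchanged, so the arc remains.

*Case (b): $c_i=1$ and $i\le j-1$.* Every element of $C_{B_1}(a_{i-1})$ has distance at most $i$. So $C_{B_1}(a_{i-1})\subseteq X\subseteq B_3'$. By (2), $a_i\in C_{B_3'}(a_{i-1})$. The arc remains, and $a_i$ now has color 3.

*Case (c): $c_i=3$.* Here $i\ge j+1$, so $a_i\notin Y$ by (3), and $a_i$ keeps color 3. There was no arc from $X$ to $a_i$, since such an arc would give $\delta(a_i)\le j$. Thus $X\subseteq\operatorname{cl}(B_3-a_i)$, and so
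$$\operatorname{cl}(B_3'-a_i)\subseteq\operatorname{cl}(B_3-a_i).$$
The right side does not contain $a_{i-1}$, so the arc remains.

*Case (d): $c_i=1$ and $i\ge j$.* Since $c_j=2$ and $c_{j+1}=3$, we have $i\ge j+2$. So $a_i\notin X$, and $a_i$ keeps color 1. By (3) there was no arc from $Y$ to $a_i$. Thus $Y\subseteq\operatorname{cl}(B_1-a_i)$, and so
$$\operatorname{cl}(B_1'-a_i)\subseteq\operatorname{cl}(B_1-a_i).$$
Again the arc remains.

Therefore $a_0\to\dots\to a_m$ is a path for the new coloring. In that coloring, $a_1,\dots,a_{j+1}$ all have color 2 or 3. This contradicts the maximality of $j$.

Steps 2 and 3 prove the first assertion of the theorem.

**The example for $k=2$.** Let $v_1,v_2,v_3,h$ be a basis of $\mathbb F_2^4$, and put $v=v_1+v_2+v_3$. Consider the binary matroid on the nine labelled vectors
$$p_i=v_i,\quad q_i=v_i+h\quad(i=1,2,3),\qquad z=v,\quad x=v,\quad y=h.$$
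The six vectors $p_i,q_i$ form the same matroid as each of the three blocks of Larson's example [Lar]. We have partitions into bases
$$E-x=\{p_1,p_2,p_3,y\}\sqcup\{q_1,q_2,q_3,z\},$$
$$E-y=\{p_1,q_1,p_2,z\}\sqcup\{q_2,p_3,q_3,x\}.$$

Suppose that a basis $B$ occurs in a partition of $E-x$ and in a partition of $E-y$. Put $A=E\setminus(B\cup\{x,y\})$. Then $A+x$ and $A+y$ are bases.

Since $z$ is parallel to $x$, we have $z\in B$. Since $p_i+q_i=y$, the three-element set $A$ contains exactly one element of each pair $\{p_i,q_i\}$. Its sum is therefore $v$ or $v+h$, and it must be $v+h$ because $A+x$ is independent. The six vectors $p_i,q_i$ sum to $h$, so the elements of $B-z$ sum to $v=z$. Thus $B$ is dependent, a contradiction. ∎

### The version for base polytopes

Say that a base polytope $P$ has **property $(\mathrm E_s)$** if, for every $k\ge s$, any two lattice points of $kP$ that differ by a root have $k$-decompositions with $k-s$ summands in common.

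**Corollary 3.1.** *Every base polytope has property $(\mathrm E_2)$. Moreover, $(\mathrm E_1)$ holds as soon as it holds for $k=2$.*

*Proof.* Let $w,w'\in kP$ be lattice points with $w'-w=\mathbf e_x-\mathbf e_y$. Define $a_e=\lfloor\min(w_e,w'_e)/k\rfloor$. Both $w/k$ and $w'/k$ lie in the cube $a+[0,1]^E$. By (P1) and (P2), the intersection of $P$ with this cube is $a+P(M)$ for a matroid $M$. So we may assume that $P=P(M)$.

Replace each element $e$ by $\max(w_e,w'_e)$ parallel copies, deleting it if this number is zero. Removing one copy of $x$ leaves the multiset $w$, and removing one copy of $y$ leaves $w'$. By (1), both can be partitioned into $k$ bases. Theorem B now gives $(\mathrm E_2)$.

For the second assertion, first find $k-2$ common summands. Then apply the case $k=2$ of $(\mathrm E_1)$ to what remains. ∎

## 4. Proof of Theorem A

Lasoń [Las, §2] showed that his conjecture would bound the degrees of generators if combined with a second conjecture, on connectivity under single exchanges. We avoid the second conjecture by walking along edges of an intersection of two base polytopes. One step may exchange many elements, but these exchanges take place in different factors of a face. The description of edges used here is standard in the theory of polymatroid intersection.

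**Lemma 4.1.** *Let $N,L$ be base polytopes. Any two lattice points of $N\cap L$ are joined by a sequence of lattice points of $N\cap L$ in which consecutive points $q,q'$ satisfy the following condition: some face $F$ of $L$ contains $q$ and $q'$, and the restriction of $q-q'$ to each block of $F$ is zero or a root.*

*Proof.* Let $p,p'$ be the two points. By (P2), we may replace $N$ by its intersection with the smallest box containing $p$ and $p'$. Then $p$ and $p'$ are vertices of $N\cap L$. The graph of a polytope is connected, so it suffices to join the endpoints of one edge. These endpoints are lattice points by (P4).

Let $G$ and $F$ be the smallest faces of $N$ and $L$, respectively, that contain the midpoint $o$ of the edge. Both contain the whole edge. A vector $d$ satisfies $o\pm\varepsilon d\in N\cap L$ for small $\varepsilon>0$ exactly when $d\in\operatorname{lin}G\cap\operatorname{lin}F$. So this intersection is the line parallel to the edge.

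Form a bipartite multigraph whose vertices are the blocks of $G$ on one side and the blocks of $F$ on the other. Each $e\in E$ is an edge joining the two blocks that contain it. By (P3), $\operatorname{lin}G\cap\operatorname{lin}F$ consists of the edge weightings that sum to zero at every vertex.

The support of a nonzero such weighting has no vertex of degree one. It therefore contains a cycle, possibly of length two. Let $d$ be the vector with entries alternately $+1$ and $-1$ on this even cycle and $0$ elsewhere. Then $d$ lies in $\operatorname{lin}G\cap\operatorname{lin}F$ and hence spans it. The cycle visits each vertex at most once, so $d$ restricts to zero or a root on each block of $F$.

The endpoints of the edge differ by an integer multiple of $d$. Walking between them in steps of $\pm d$ gives the required sequence. ∎

**Proposition 4.2.** *Let $s\geq1$. If $P$ has property $(\mathrm E_s)$, then $I_P$ is generated in degree at most $s+1$.*

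*Proof.* We first note that each factor $F_j$ of a face $F=F_1\times\dots\times F_n$ of $P$ has property $(\mathrm E_s)$. Given two lattice points of $kF_j$ that differ by a root, extend both by the same lattice point of $k\prod_{l\ne j}F_l$, and apply $(\mathrm E_s)$ in $P$. All summands obtained lie in $F$, because $F$ is a face. Now project them to $F_j$.

We prove by induction on $k$ that any two $k$-decompositions of a vector $u$ are connected by $(s+1)$-moves. This is trivial for $k\le s+1$. Let $k\ge s+2$, and put
$$L=u-(k-1)P.$$
By (1), the lattice points of $P\cap L$ are exactly the points that occur in some $k$-decomposition of $u$. By induction, two decompositions with a common summand are connected.

It therefore suffices to take consecutive points $q,q'$ as in Lemma 4.1, applied to $P$ and $L$, and to find a decomposition containing $q$ and one containing $q'$ that differ by an $(s+1)$-move.

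The face of $L$ in the lemma has the form $u-(k-1)F$, where $F=F_1\times\dots\times F_n$ is a face of $P$ with the same blocks. Put $w=u-q$ and $w'=u-q'$. Their restrictions $w_j,w'_j$ to the $j$-th block lie in $(k-1)F_j$, and they are equal or differ by a root. By (1) in the first case and $(\mathrm E_s)$ in the second, there are lattice points of $F_j$ with
$$w_j=b_{j,1}+\dots+b_{j,k-1},\qquad w_j'=b'_{j,1}+\dots+b'_{j,k-1},\qquad b_{j,i}=b'_{j,i}\ \text{ for } i>s.$$
Set $b_i=(b_{1,i},\dots,b_{n,i})$ and $b'_i=(b'_{1,i},\dots,b'_{n,i})$. These are lattice points of $F\subseteq P$, and
$$u=q+b_1+\dots+b_{k-1}=q'+b_1'+\dots+b'_{k-1}.$$
Since $b_i=b_i'$ for $i>s$, the two decompositions differ by an $(s+1)$-move. ∎

Theorem A follows from Corollary 3.1 and Proposition 4.2 with $s=2$. ∎

## 5. Proof of Theorem C

### Dilations

We use the standard regrouping argument, as in [Las, §3]. By (1), each $k$-decomposition of $u$ in $cP$ arises from a $kc$-decomposition in $P$ by dividing the summands into $k$ groups of size $c$. Two groupings of the same summands are connected by swapping summands between two groups at a time. Each swap is a 2-move in $cP$.

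By Theorem A, any two $kc$-decompositions of $u$ in $P$ are connected by 3-moves. Before each such move, regroup so that the summands involved lie in two groups. This is possible because $2c\ge3$. The move is then a 2-move in $cP$. This proves part 1.

### Minkowski sums

The base polytope $P\times Q$ has a quadratic toric ideal. Indeed, one can transform the sequence of first coordinates of a decomposition by 2-moves, including transpositions, and then do the same for the second coordinates.

The polytope $P+Q$ is obtained from $P\times Q$ by repeatedly replacing two coordinates by their sum. So it suffices to prove the following statement: if $R$ is a base polytope with $I_R$ generated by quadrics, and $\pi$ replaces the coordinates $z_x,z_y$ by $z_x+z_y$, then $I_{\pi(R)}$ is generated by quadrics.

The image $\pi(R)$ is a base polytope by (P1). Each of its lattice points lifts to a lattice point of $R$, since on the fiber over it the defining inequalities of $R$ give integer bounds on $z_x$.

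Take two $k$-decompositions of the same vector in $\pi(R)$, with $k\geq2$, and lift their summands. The sums of the lifts are lattice points $w,w'\in kR$ that differ by an integer multiple of $\mathbf e_x-\mathbf e_y$. Consider the lattice points of the segment $[w,w']$. The decompositions of any one of them are connected by 2-moves, by hypothesis. By $(\mathrm E_2)$, two consecutive points have decompositions with $k-2$ common summands. The images of these two decompositions under $\pi$ have the same sum, so they differ by a 2-move. This proves part 2.

### Simple polytopes

By Corollary 3.1 and Proposition 4.2, it suffices to prove $(\mathrm E_1)$ for $k=2$. Let $w$ and $w+\alpha$ be lattice points of $2P$, where $\alpha$ is a root. Then $\alpha\in\operatorname{lin}P$. For $c=1,2$, put
$$R_c=cP\cap(cP-\alpha).$$
Choose one defining inequality $z(S)\le\rho(S)$ for each facet of $P$. Inside the affine hull of $cP$, the polytope $R_c$ is defined by the corresponding inequalities
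$$z(S)\le c\rho(S)-\max(0,\alpha(S)).\tag{4}$$

We claim that $R_1$ is a base polytope and that $R_2=P+R_1$.

Fix a vertex $v$ of $P$, and let $\gamma_1,\dots,\gamma_d$ be the roots pointing along the edges at $v$. Since $P$ is simple, they form a basis of $\operatorname{lin}P$. Viewed as arcs on $E$, they therefore form a forest. Number the sets $S_1,\dots,S_d$ defining the facets at $v$ so that $\gamma_i(S_l)=0$ for $i\neq l$. Then $\gamma_i(S_i)<0$, so $\gamma_i(S_i)=-1$.

The root $\alpha$ is the signed sum of the arcs along a path in this forest:
$$\alpha=\sum_{i\in I^+}\gamma_i-\sum_{i\in I^-}\gamma_i,$$
where $I^+$ indexes the forward arcs and $I^-$ the backward arcs.

Let $I$ be either $I^+$ or $I^-$, and put $\beta=\sum_{i\in I}\gamma_i$. We show that $v+\beta\in P$. The edges indexed by $I$ span a face $F=F_1\times\dots\times F_n$ at $v$. Its blocks are the connected components of the graph on $E$ with arcs $\gamma_i$, $i\in I$. Each component is a directed path or a single vertex. So the restriction $\beta_j$ of $\beta$ to each block is a root or zero.

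We have $v_j+\varepsilon\beta_j\in F_j$ for small $\varepsilon>0$. Hence any defining inequality of $F_j$ with $\beta_j(S)>0$ has positive slack at $v_j$. This slack is an integer and $\beta_j(S)\le1$, so $v_j+\beta_j\in F_j$. Thus $v+\beta\in F\subseteq P$.

It follows that the lattice point $v^*=v+\sum_{i\in I^-}\gamma_i$ lies in $R_1$. For $S=S_1,\dots,S_d$, equality holds in (4) at $v^*$ when $c=1$, and at $v+v^*$ when $c=2$.

Let $\ell$ be a linear functional that is maximized on $P$ at $v$. On $\operatorname{lin}P$, it is a nonnegative combination of the functionals $z(S_i)$. So $\ell$ is maximized on $R_1$ at $v^*$ and on $R_2$ at $v+v^*$. As $v$ varies, this shows two things:

- $R_2$ and $P+R_1$ have the same support function, so they are equal.
- $R_1$ has integral vertices and its normal fan is refined by that of $P$. Its edges are thus parallel to roots, and it is a base polytope by (P1).

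This proves the claim. Now $w\in R_2$, so (1) gives $w=b+a$ with lattice points $b\in P$ and $a\in R_1$. The decompositions $w=b+a$ and $w+\alpha=b+(a+\alpha)$ share the summand $b$. This proves part 3. ∎

## 6. Proof of Theorem D

It suffices to show that $P(M)$ has property $(\mathrm E_1)$ for every $\mathbb F$-representable $M$. Then $I_M$ is generated by quadrics by Proposition 4.2, and these are spanned by symmetric exchange binomials by hypothesis.

Suppose that $(\mathrm E_1)$ fails. By Corollary 3.1 it fails for $k=2$. After taking parallel copies, we obtain a family $G$ of $2r-1$ vectors in $V=\mathbb F^r$ and two further vectors $x,y$. Both $G+x$ and $G+y$ can be partitioned into two bases, but never with a basis in common.

Call a partition $G=A\sqcup B$ a *splitting* if $B$ is a basis and $A$ is independent. Say that it has *type $x$* if $A+x$ is a basis, and *type $y$* if $A+y$ is a basis. Both types occur, and no splitting has both types.

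We join three copies in a cycle, a shape also seen in Larson's example [Lar]. Take copies $(V_i,G_i,x_i,y_i)$ for $i\in\mathbb Z/3$. In $V_1\oplus V_2\oplus V_3$, put $z_i=y_i+x_{i+1}$. Let $\widetilde M$ be the matroid of the $6r$ vectors
$$G_1\cup G_2\cup G_3\cup\{z_1,z_2,z_3\}.$$

Consider a partition of these vectors into two bases of $V_1\oplus V_2\oplus V_3$. It induces a splitting $G_i=A_i\sqcup B_i$ for each $i$. Let $\varphi_i$ be a linear form on $V_i$ whose kernel is spanned by $A_i$, extended by zero to the other summands.

For either basis $D$ in the partition, consider the matrix $(\varphi_i(z_l))$, where $i$ ranges over the indices with $D\cap G_i=A_i$ and $l$ ranges over those with $z_l\in D$. This matrix is square and nonsingular. Choose a nonzero term in each of the two determinants. Together they give a permutation $\sigma$ of $\mathbb Z/3$ with $\varphi_i(z_{\sigma(i)})\ne0$ for all $i$. Now
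$$\varphi_i(z_i)=\varphi_i(y_i),\qquad \varphi_i(z_{i-1})=\varphi_i(x_i),\qquad\varphi_i(z_{i+1})=0.$$
So $\sigma$ is the identity or the shift $i\mapsto i-1$. Hence the three splittings all have type $y$ or all have type $x$.

Both cases occur. Indeed, choose three splittings of the same type. The full $3\times3$ matrix $(\varphi_i(z_l))$ then has exactly one nonzero entry in each row and column. So $A_1\cup A_2\cup A_3\cup\{z_1,z_2,z_3\}$ and $B_1\cup B_2\cup B_3$ are bases.

A symmetric exchange moves only two elements. It leaves at least one of the three splittings unchanged, so it preserves the type. Two partitions of different types therefore give a quadric in $I_{\widetilde M}$ outside the span of the symmetric exchange binomials. Since $\widetilde M$ is $\mathbb F$-representable, this contradicts the hypothesis. ∎

## 7. The remaining case

The proof of Proposition 4.2 works equally well when the distinguished summand $q$ ranges over an arbitrary base polytope $N$ and the other summands range over $P$. Such decompositions are therefore also connected by 3-moves.

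In this generality three is optimal. Let $P$ be the base polytope of the nine-element matroid in Section 3, and let $N$ be the segment $[\mathbf e_x,\mathbf e_y]$. The all-ones vector has decompositions in $N+P+P$ that use $\mathbf e_x$, and others that use $\mathbf e_y$. No 2-move passes from one kind to the other, since it would leave a common basis. So removing the cubics from Theorem A, if it is possible, must use that all three summands come from the same polytope.
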